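\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathfrak V}

\begin{document}

\title[Groups satisfying a law]{Finite and orderable groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a nontrivial group word. We prove that there are numbers $d$ and $p_0$, depending only on $w$, such that a finite group satisfying the law $w=1$ is soluble with derived length at most $d$ whenever its order has no prime divisor smaller than $p_0$. Thus a pro-$p$ group satisfying a law is soluble if $p$ is large relative to the law. An orderable group satisfying a law is shown to be soluble provided that for each element $x$ some subgroup $E_n(x)$, generated by the commutators $[y,{}_n\,x]$, satisfies the maximal condition. These results carry theorems of Zelmanov and of Kim and Rhemtulla from the Engel laws over to all laws. An example shows that orderability alone does not force solubility.
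\end{abstract}
\maketitle

\section{Introduction}

A group $G$ satisfies a law if some nontrivial word $w$ takes only the value $1$ on $G$. One example is the $n$-Engel law $[y,{}_n\,x]=1$, where $[y,{}_0\,x]=y$ and $[y,{}_{i+1}\,x]=[[y,{}_i\,x],x]$. For $x\in G$ we write $E_n(x)$ for the subgroup generated by all the elements $[y,{}_n\,x]$ with $y\in G$. A group is orderable if it has a total order invariant under multiplication on both sides. A number is called $w$-bounded if it has an upper bound depending only on $w$.

Zelmanov proved that torsion-free nilpotent $n$-Engel groups have $n$-bounded class, and that the same holds for finite $n$-Engel $p$-groups once $p$ is large enough (\cite{z89}, see also \cite{bume}). Kim and Rhemtulla deduced that orderable $n$-Engel groups are nilpotent \cite{kr}. Shumyatsky extended their theorem to orderable groups in which the subgroups $E_n(x)$ are polycyclic of bounded Hirsch length \cite{shu}.

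Much less is known about arbitrary laws, for which the natural conclusion is solubility. Navas obtained it for groups of analytic diffeomorphisms of the interval \cite{navas}. For finite groups a law bounds the nonsoluble length \cite{flp}. It does not bound the derived length, because for every prime $p\geq5$ there are finite groups of exponent $p$ with arbitrarily large derived length \cite{raz}. De Cornulier and Mann asked whether a residually finite group satisfying a law must be amenable \cite{cm}.

The purpose of this article is to show that, for a given law, finitely many primes account for all such examples.

\begin{theorem}\label{main}
Let $w$ be a nontrivial group word. There are $w$-bounded numbers $d$ and $p_0$ with the following property. If a finite group $G$ satisfies the law $w=1$ and $|G|$ has no prime divisor smaller than $p_0$, then $G$ is soluble with derived length at most $d$.
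\end{theorem}

For instance, the theorem applies to groups whose two-generator subgroups have derived length at most a given number. It also has consequences for infinite groups.

\begin{corollary}\label{cor}
A group $G$ satisfying the law $w=1$ is soluble with $w$-bounded derived length in each of the following cases.
\begin{enumerate}
\item $G$ is residually a finite $p$-group for some prime $p\geq p_0$.
\item $G$ is residually torsion-free nilpotent.
\item $G$ is orderable, and for each $x\in G$ there is $n$ such that $E_n(x)$ satisfies the maximal condition on subgroups.
\end{enumerate}
In case {\rm(3)} the group is also locally polycyclic.
\end{corollary}

In Section 5 we show that the Engel-like condition in (3) cannot be omitted. Our arguments give no explicit values of $d$ and $p_0$, and they say nothing about the primes below $p_0$.

Lie methods alone do not reach Theorem \ref{main}, since the nilpotency class of a $p$-group may be far larger than $p$. The main step is the following result, which seems to be of independent interest. Call a group {\it polydivisible} if it has a finite normal series with divisible abelian factors.
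\medskip

{\em A polydivisible group satisfying the law $w=1$ has $w$-bounded derived length.}
\medskip

This is proved in Section 4 by passing back and forth between permutation actions and modules, shortening a relation at each round. Following the trajectory of a point under the initial segments of a word is an idea of Ab\'ert \cite{abert}, also used in \cite{flp}. The elimination of terms from a linear relation imitates Artin's proof of the independence of characters.

The nilpotent case is needed as an input and is treated in Section 3. It rests on a special case of the question whether a variety of Lie algebras not containing $sl_2$ is soluble. Other cases were settled by Vais \cite{vais} and Mishchenko \cite{mis}. The use of superalgebras there is modelled on \cite{z88}.

\section{Preliminaries}

All fields have characteristic zero, and varieties of Lie algebras are taken over $\Q$. We use the following known results.
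\begin{enumerate}
\item[(A)] A Lie algebra satisfying an identity $(\ad x)^n=0$ is nilpotent \cite{z88}.
\item[(B)] A Lie algebra which satisfies a nontrivial identity, and in which every operator $\ad x$ is algebraic, is locally finite-dimensional \cite{z83}.
\item[(C)] Let $P$ be a prime nonassociative algebra and $C$ the algebraic closure of its extended centroid. Let $Q=CP$ be obtained from the central closure of $P$ by extending scalars to $C$. Then $Q$ is prime. If $y_1,\dots,y_n\in Q$ are linearly independent over $C$, then some operator $T$ in the multiplication algebra of $Q$ satisfies $Ty_1\neq0$ and $Ty_2=\dots=Ty_n=0$ \cite{emo}.
\item[(D)] If a superspace $V$ has $h$ even and $h$ odd basis vectors and $N<(h+1)^2$, then the group algebra $\Q S_N$ acts faithfully on $V^{\otimes N}$ \cite{br}.
\item[(E)] A group is not a finite union of cosets of subgroups of infinite index \cite{neu}.
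\end{enumerate}

Put $\delta_0=y_1$, and let $\delta_{k+1}$ be the commutator of two copies of $\delta_k$ in disjoint variables. If $S$ is a subspace of a Lie algebra, $US$ denotes the ideal it generates. The span of the elements $\ad z_1\cdots\ad z_l(s)$ with $s\in S$ and $l\leq m$ is denoted by $U_mS$.

Let $f(y_1,\dots,y_s)$ be a multilinear Lie polynomial and $x$ one more variable. For a commutative polynomial $q(t_1,\dots,t_s)$ we define $f^q$ by linearity in $q$, starting from
$$f^{\,t_1^{n_1}\cdots t_s^{n_s}}=f\big((\ad x)^{n_1}y_1,\dots,(\ad x)^{n_s}y_s\big).$$
If $f^q=0$ is an identity, then so is $f^{qq'}=0$ for every $q'$.

Given a group word $w(x_1,\dots,x_n)$, let $\mathfrak L_w$ be the variety defined by the multihomogeneous components of the Lie series $\log w(e^{x_1},\dots,e^{x_n})$.

\begin{lemma}\label{twist}
Suppose that the letter $x$ occurs in the reduced word $w$ with exponent sum zero. Write $w$ as a word $v$ in the conjugates $x^iz_jx^{-i}$ of the other letters, regarded as new letters. If $\mathfrak L_v$ satisfies $\delta_k=0$, then $\mathfrak L_w$ satisfies $\delta_k^\Delta=0$ for some polynomial $\Delta\neq0$.
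\end{lemma}

\begin{proof}
Call a multilinear polynomial $g$ torsion if $g^q=0$ holds in $\mathfrak L_w$ for some $q\neq0$. This property is preserved by linear combinations, by commutation with a new variable, and by substituting a commutator of new variables for a variable. It is therefore enough to show that the full linearizations of the components of $\log v$ are torsion.

Take variables $y_1,\dots,y_s$ and assign each $y_l$ to a letter $z_{j(l)}$. In $w$ replace $x$ by $e^x$, and each $z_j$ by the exponential of the sum of the variables assigned to it. For $\mathbf i=(i_1,\dots,i_s)$ let $g_{\mathbf i}$ be the multilinear part of $\log v$ obtained by assigning $y_l$ to the letter $x^{i_l}z_{j(l)}x^{-i_l}$. Only finitely many $g_{\mathbf i}$ are nonzero, and every full linearization arises in this way.

Put $\lambda_{\mathbf i}=i_1t_1+\dots+i_st_s$. The part of $\log w$ which is multilinear in the $y_l$ and has degree $n$ in $x$ equals $\frac1{n!}\sum_{\mathbf i}g_{\mathbf i}^{\lambda_{\mathbf i}^n}$. Hence $\sum_{\mathbf i}g_{\mathbf i}^{\pi(\lambda_{\mathbf i})}=0$ holds in $\mathfrak L_w$ for every one-variable polynomial $\pi$ with coefficients in $\Q[t_1,\dots,t_s]$. Since the forms $\lambda_{\mathbf i}$ are distinct, we can choose $\pi$ vanishing at all of them except any prescribed one.
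\end{proof}

\begin{lemma}\label{pbw}
Let $\V$ be a variety satisfying $\delta_k^\Delta=0$ with $\Delta\neq0$, and put $r=2^k$. There is a number $m$ such that
$$\delta_k(Uc_1,\dots,Uc_r)\subseteq U_mc_1+\dots+U_mc_r$$
for all elements $c_i$ of any algebra $L\in\V$. In particular $(US)^{(k)}\subseteq U_mS$ for every subspace $S$.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is homogeneous. Let $t_1^{n_1}\cdots t_r^{n_r}$ be its lexicographically largest monomial. For a vector space $E$ let $\mathfrak a(E)$ be the ideal of $S(E)^{\otimes r}$ generated by all $z^{n_1}\otimes\dots\otimes z^{n_r}$ with $z\in E$.

Suppose first that $E$ has a basis $e_1,\dots,e_r$. If $(\xi_1,\dots,\xi_r)$ is a zero of $\mathfrak a(E)$, then one of the functionals $\xi_i$ is zero. By the Nullstellensatz, $e_1^{m_0}\otimes\dots\otimes e_r^{m_0}\in\mathfrak a(E)$ for some $m_0$. Now specialize the $e_i$ to arbitrary elements of $L$. Since powers span symmetric powers, $\mathfrak a(L)$ contains every component of multidegree $(d_1,\dots,d_r)$ in which all $d_i\geq m_0$.

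The linear map $u_1\otimes\dots\otimes u_r\mapsto\delta_k(u_1c_1,\dots,u_rc_r)$ on $U(L)^{\otimes r}$ vanishes on the right ideal generated by the elements
$$\Delta(z\otimes1\otimes\dots\otimes1,\ \dots,\ 1\otimes\dots\otimes1\otimes z),\qquad z\in L.$$
Order multidegrees first by total degree and then lexicographically. Modulo this right ideal, a tensor with all degrees at least $m_0$ is a sum of tensors of smaller multidegree. So it suffices to consider tensors in which some $u_i$ has degree less than $m_0$. Their images lie in $U_{m_0+k}c_i$.
\end{proof}

\section{On torsion-free nilpotent groups satisfying a law}

This section is devoted to the following statement.

\begin{proposition}\label{nilp}
There is a $w$-bounded number $d_0$ such that every torsion-free locally nilpotent group satisfying the law $w=1$ has derived length at most $d_0$.
\end{proposition}

It will be deduced from a result on Lie algebras.

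\begin{proposition}\label{lie}
If a variety $\V$ satisfies an identity $\delta_k^\Delta=0$ with $\Delta\neq0$ and does not contain $sl_2(\Q)$, then $\V$ is soluble.
\end{proposition}

Until Proposition \ref{lie} is proved we assume that $\V$ satisfies its hypotheses and is not soluble, and we keep $r$ and $m$ from Lemma \ref{pbw}. A Lie superalgebra is said to lie in $\V$ if its Grassmann envelope does. Applied to the free algebra of $\V$, Lemma \ref{pbw} yields multilinear identities. It therefore also holds for homogeneous elements of such superalgebras.

Let $F$ be the free superalgebra of $\V$ on infinitely many even and infinitely many odd generators. Call a subset of $F$ {\it large} if the ideal it generates is not soluble.

\begin{lemma}\label{young}
Let $\psi$ be a Lie monomial in some fixed homogeneous elements of $F$ and some variables, each variable occurring once. If the values of $\psi$ at homogeneous elements form a large set, then one of these values is large.
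\end{lemma}

\begin{proof}
Fix the value $x$ of the first variable, and let $I(x)$ be the ideal generated by the resulting values of $\psi$. By induction on the number of variables, it is enough to show that some $I(x)$ is not soluble. Suppose that all are soluble. Free generators of equal parity which do not occur in $\psi$ are permuted by automorphisms of $F$. Hence there is $\ell\geq1$ such that $I(x)^{(\ell)}=0$ for all these generators.

Let $N=2^n$. The sum of the ideals $I(x)$ is not soluble. So there are monomials $g_i(x)$, linear in $x$ and with values in $I(x)$, such that
$$g(x_1,\dots,x_N)=\delta_n(g_1(x_1),\dots,g_N(x_N))$$
is nonzero at some homogeneous elements. It is then nonzero when the $x_i$ are distinct new even generators. Indeed, these can be sent to any homogeneous elements, the odd ones being multiplied by distinct Grassmann generators.

Put $h=\lfloor\sqrt N\rfloor$, and take $h$ further even and $h$ further odd generators. We claim that $g(v_1,\dots,v_N)\neq0$ for some $v_i$ chosen among them. Otherwise substitute $\sum_i\xi_{v,i}x_i$ for each of these generators $v$, where the $\xi_{v,i}$ are supercommuting indeterminates with the parity of $v$. Collecting the terms multilinear in the $x_i$, we obtain
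$$\sum_{\sigma\in S_N}c(\sigma)\,g(x_{\sigma1},\dots,x_{\sigma N})=0$$
for every matrix coefficient $c$ of the representation in (D). By (D) these coefficients span all functions on $S_N$. This gives $g=0$, which is false.

Some generator $v$ occurs at least $N/2h\geq2^{n/2-1}$ times among $v_1,\dots,v_N$. On the other hand, if $j\geq1$ and more than $(n+1)^{j-1}$ arguments of $\delta_n$ lie in an ideal $I$, then the value lies in $I^{(j)}$. This follows by induction on $n$: either one half of $\delta_n$ has more than $n^{j-1}$ such arguments, or both halves lie in $I^{(j-1)}$. For large $n$ we obtain $g(v_1,\dots,v_N)\in I(v)^{(\ell)}=0$, a contradiction.
\end{proof}

\begin{lemma}\label{prime}
The variety $\V$ contains a nonzero prime superalgebra $P$ which is free, on infinitely many even and odd generators, with respect to its own graded identities.
\end{lemma}

\begin{proof}
By Lemma \ref{young} there is a large homogeneous element $u_0$. If $u_i$ is large, then so is the set $[U_mu_i,U_mu_i]$, because it contains $(Uu_i)^{(k+1)}$. This set is spanned by the values of finitely many monomials, so Lemma \ref{young} gives a large homogeneous $u_{i+1}\in[Uu_i,Uu_i]$. Let $\overline F$ be the quotient of $F$ by a graded ideal which is maximal subject to containing no $u_i$. Any two nonzero graded ideals of $\overline F$ have nonzero product.

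Let $P$ be the free superalgebra for the graded identities of $\overline F$. Given two nonzero homogeneous elements of $P$, some homomorphism to $\overline F$ kills neither of them, since $\Q$ is infinite. It follows that nonzero graded ideals of $P$ also have nonzero product.

Finally, let $u=u_{\bar0}+u_{\bar1}$ be a nonzero element of an arbitrary two-sided ideal. For odd $z$ this ideal contains $[z,u]\pm[u,z]$, hence $[z,u_{\bar0}]$ and $[z,u_{\bar1}]$. If all these elements vanish, then $u$ centralizes the ideal $P_{\bar1}+[P_{\bar1},P_{\bar1}]$. In that case $P_{\bar1}=0$ and $u$ is even. Thus every nonzero ideal contains a nonzero homogeneous element, and $P$ is prime.
\end{proof}

Let $Q=CP$ be as in (C). The intersection $CP_{\bar0}\cap CP_{\bar1}$ is an ideal on which the product is both symmetric and skew, so it is zero. Hence $Q$ is a Lie superalgebra, and it satisfies the graded identities of $P$. Tensor products of copies of $Q$ are taken over $C$.

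\begin{lemma}\label{dense}
Let $\tau$ be a nonzero tensor in $Q^{\otimes(n+1)}$, homogeneous in each factor, and let $\mu$ be a multilinear Lie monomial of degree $n$. There are products $T_1,\dots,T_n$ of operators $\ad z$, with homogeneous $z$, such that $\tau$ is not annihilated by
$$y_1\otimes\dots\otimes y_{n+1}\mapsto[\mu(T_1y_1,\dots,T_ny_n),y_{n+1}].$$
\end{lemma}

\begin{proof}
By linearity we may allow linear combinations of such products. Applying (C) to the first $n$ factors in turn, we transform $\tau$ into a nonzero tensor $y_1\otimes\dots\otimes y_{n+1}$ with homogeneous $y_i$. The ideal $\mu(Uy_1,\dots,Uy_n)$ is nonzero, so it does not centralize $y_{n+1}$.
\end{proof}

Fix an even free generator $a$ of $P$, and an algebraically closed field $\Omega$ of infinite transcendence degree over $C$. For a multilinear polynomial $f(y_1,\dots,y_s)$ over $C$, let $\Ann f$ be the ideal of all $q\in C[t_1,\dots,t_s]$ such that $f^q$, with $x=a$, vanishes on the Grassmann envelope of $Q$. Let $Z(f)\subseteq\Omega^s$ be the zero set of $\Ann f$.

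\begin{lemma}\label{link}
Let $f_1,\dots,f_n$ be multilinear polynomials in disjoint sets of variables. Let $\alpha_i$ be a generic point of a component of $Z(f_i)$, the fields $C(\alpha_i)$ being algebraically independent over $C$. Let $\mu$ be a multilinear monomial of degree $n$. Then operators $\ad z$, with new variables $z$, can be inserted in front of some proper subexpressions of $\mu(f_1,\dots,f_n)$ in such a way that the resulting polynomial $f$ has a point of $Z(f)$ extending $(\alpha_1,\dots,\alpha_n)$.
\end{lemma}

\begin{proof}
Mark some variables of a polynomial $g$. Say that $g$ survives at a point $\beta$ if $\beta$ is a zero of every element of $\Ann g$ that involves only the $t_i$ attached to marked variables. Suppose that $g$ survives at $\beta$ and $g'$ survives at $\beta'$. We claim that for some $l\leq m$ the polynomial $[\ad z_1\cdots\ad z_l(g),g']$, with the $z_i$ unmarked, survives at $(\beta,\beta')$.

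If not, all these polynomials are annihilated by a single $q$ in the marked variables with $q(\beta,\beta')\neq0$. Take copies $g_1,\dots,g_r$ of $g$ in disjoint variables, and let $q'$ be the product of the corresponding $r$ copies of $q$. By Lemma \ref{pbw}, $q'$ annihilates $[\delta_k(T_1g_1,\dots,T_rg_r),g']$ for all products $T_i$ of operators $\ad z$. By Lemma \ref{dense}, it annihilates $g_1\otimes\dots\otimes g_r\otimes g'$, whatever parities are given to the variables.

The ideal $\Ann g$ is the intersection of the annihilators for the finitely many choices of parities. So there is a choice for which $g$ survives at $\beta$, and likewise for $g'$. The annihilator of a tensor product of cyclic modules is generated by the annihilators of the factors. Hence $q'$ vanishes at $(\beta,\dots,\beta,\beta')$. But its value there is $q(\beta,\beta')^r\neq0$. This proves the claim.

Mark the variables of the $f_i$. Repeated use of the claim produces a polynomial $f$ which survives at $\alpha=(\alpha_1,\dots,\alpha_n)$. The contraction of $\Ann f$ to the marked variables contains every $\Ann f_i$, and $\alpha$ is a generic point of a component of $\prod Z(f_i)$. So the prime ideal of $\alpha$ is minimal over this contraction. It is therefore the contraction of a prime containing $\Ann f$.
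\end{proof}

\begin{lemma}\label{alg}
The operator $\ad a$ on $Q$ is algebraic over $C$.
\end{lemma}

\begin{proof}
Suppose not, so that $Z(y)=\Omega$ for a single variable $y$. We shall prove by induction on $j$ that
\begin{equation}\label{Fj}
Z([f,\delta_j])=Z(f)\times\Omega^{2^j}\quad\text{for every multilinear }f.
\end{equation}
For $j=k$ and $f=y$ this contradicts $\Delta\in\Ann\delta_k$. The inclusion $\subseteq$ is clear. So if (\ref{Fj}) fails for $f$, there is a generic point $\alpha$ of a component of $Z(f)$ such that
\begin{equation}\label{bad}
(\alpha,\gamma)\notin Z([f,\delta_j])\ \text{ for all $\gamma$ algebraically independent over }C(\alpha).
\end{equation}

We use the following construction. Attach to each of finitely many variables an element of $\Omega$, called its root. The root of a monomial is the sum of the roots of its variables. Factor the free Lie algebra on these variables by the span of the monomials with a repeated variable and of the multilinear polynomials $g$ whose tuple of roots lies outside $Z(g)$. This span is an ideal, and the quotient $L$ belongs to $\V$. A multilinear polynomial $g$ is nonzero in $L$ precisely when its tuple of roots lies in $Z(g)$. More generally, $g(g_1,\dots,g_s)=0$ in $L$ if the tuple of roots of the monomials $g_i$ lies outside $Z(g)$.

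Let $W$ be a subfield of $\Omega$. A {\it $j$-value over $W$} is an element $\delta_j(g_1,\dots,g_{2^j})$ of $L$, where the $g_i$ are monomials whose roots are algebraically independent over $W$. If the root of a monomial $z$ is algebraic over $W$, then $\ad z$ maps a $j$-value over $W$ to a sum of $j$-values over $W$.

Suppose that (\ref{bad}) holds with $j=0$. By Lemma \ref{link} we can construct $L$ so that $f$ has roots $\alpha$ and does not centralize $Uy$, where the root of $y$ is transcendental over $C(\alpha)$. By (\ref{bad}), $f$ centralizes the subalgebra generated by the $0$-values over $C(\alpha)$. This subalgebra is an ideal, because every monomial either is such a value or preserves their span. It contains $y$, a contradiction.

Now assume (\ref{Fj}) for $j$, and suppose that (\ref{bad}) holds with $j+1$ in place of $j$. Let $c$ be the left-normed commutator of $m+1$ copies of $\delta_j$ in disjoint variables. By (\ref{Fj}), $Z(c)$ is the whole affine space. Take two copies $f',f''$ of $f$, at generic points $\alpha',\alpha''$ of the chosen component, and $2r$ copies $c_i$ of $c$, all at independent generic points. Apply Lemma \ref{link} to
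$$\big[\,[f',\delta_k(c_1,\dots,c_r)],\ [f'',\delta_k(c_{r+1},\dots,c_{2r})]\,\big].$$
We obtain a polynomial $h=[h',h'']$ and a point $\omega\in Z(h)$. Let $u$ be a copy of $\delta_j$ in new variables whose roots are independent over $C(\omega)$, and form $L$ from all these variables. By (\ref{Fj}) we have $[h,u]\neq0$ in $L$.

Put $W=C(\alpha',\alpha'')$. Let $H$ be the subalgebra generated by the variables of $h$, and let $A$ be the unital algebra of operators on $L$ generated by $\ad H$. Let $S$ be the span of the $c_i$, and form the ideal $J=(US)^{(k)}$ inside $H$. Then $h',h''\in J$. We claim that
\begin{equation}\label{absorb}
\ad J\subseteq\sum_v(\ad v)A,
\end{equation}
where $v$ runs over the $j$-values over $W$ which lie in $H$.

By Lemma \ref{pbw}, $J\subseteq U_mS$. So $\ad J$ is contained in the span of the operators
$$\ad z_1\cdots\ad z_l\,\ad v_0\cdots\ad v_m\,T,\qquad l\leq m,\quad T\in A.$$
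Here the $z_i$ are monomials, and $v_0,\dots,v_m$ are the factors of some $c_i$ in some order. Adjoining the roots of the $z_i$ to $W$ lowers the transcendence degree of the roots of $c_i$ by at most $m$. Hence some $v_t$ is a $j$-value over the field generated over $W$ by the roots of $z_1,\dots,z_l$ and of the variables of $v_0,\dots,v_{t-1}$. Moving $\ad v_t$ to the left end produces only $j$-values over that field. This proves (\ref{absorb}).

Let $V$ be the span of the $j$-values over $C(\omega)$. It is $H$-invariant and contains $u$. By (\ref{absorb}), $[J,V]$ lies in the span of the $(j+1)$-values over $W$, and so it commutes with $f'$ and $f''$. Since $[J,V]$ is $H$-invariant, its centralizer in $H$ is an ideal. This ideal therefore contains $h'$ and $h''$. It follows that
$$[h,u]=[h',[h'',u]]-[h'',[h',u]]=0,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}]
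Let $s$ be the degree of $\ad a$, and put $q=\prod_{0\leq i<j\leq s}(t_i-t_j)$. For an operator $D$, the powers $1,D,\dots,D^s$ are linearly dependent if and only if $q(D_0,\dots,D_s)=0$ on $Q^{\otimes(s+1)}$, where $D_i$ acts on the $i$th factor. Hence $f^q$ vanishes at $x=a$ for every multilinear monomial $f$ in $y_0,\dots,y_s$ and further variables. As $a$ is a free generator, these relations are graded identities of $P$, and so of $Q$. By Lemma \ref{dense}, $\ad x$ is algebraic of degree at most $s$ for every $x\in Q_{\bar0}$.

Let $\eta$ be a Grassmann generator. The ordinary Lie algebra $L=Q_{\bar0}\oplus\eta Q_{\bar1}$ belongs to $\V$, and all its adjoint operators are algebraic. By (B) it is locally finite-dimensional. As $sl_2\notin\V$, it is locally soluble. Put $N=[Q_{\bar0},Q_{\bar0}]$. Lie's theorem and the bound on the degree give $(\ad x)^s=0$ on $Q$ for all $x\in N$. By (A) the algebra $N\oplus\eta Q_{\bar1}$ is nilpotent. Thus $Q_{\bar0}$ is soluble and $N$ acts nilpotently on $Q_{\bar1}$.

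Let $R$ be a term of the derived series of $Q$. The elements of $R_{\bar0}$ act on $R_{\bar1}/[N,R_{\bar1}]$ by commuting operators. For odd $x,y\in R$ we have $[[x,x],x]=0$ and $[[x,x],y]=-2[[x,y],x]$. Consequently the square of $\ad[x,x]$ is zero on this quotient. The elements $[x,x]$ span $[R_{\bar1},R_{\bar1}]$, so every even element of $[R,R]$ acts on the quotient nilpotently, with index at most $s$. By polarization, any product of $s$ such operators is zero. Hence the odd part of $R^{(s+1)}$ lies in $[N,R_{\bar1}]$.

Repeating this argument, we find a derived term of $Q$ with zero odd part. So $Q$ is soluble, which is impossible for a nonzero prime algebra.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nilp}]
We show by induction on the length of $w$ that $\mathfrak L_w$ is soluble. If some letter has nonzero exponent sum, then $\mathfrak L_w=0$. Otherwise the word $v$ of Lemma \ref{twist} is nontrivial and shorter than $w$, so $\mathfrak L_w$ satisfies an identity $\delta_k^\Delta=0$. If $\mathfrak L_w$ contained $sl_2$, then $w$ would vanish near the identity of $SL_2(\mathbb R)$, and hence everywhere. This is impossible because $SL_2(\mathbb R)$ has nonabelian free subgroups. Proposition \ref{lie} now applies.

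A finitely generated torsion-free nilpotent group is Zariski dense in its Malcev completion. If the group satisfies $w=1$, then so does the completion. Scaling the variables shows that the corresponding Lie algebra lies in $\mathfrak L_w$. The derived length of the group is at most that of this algebra.
\end{proof}

\section{On soluble groups with divisible factors}

In this section we prove the result announced in the introduction.

\begin{proposition}\label{poly}
A polydivisible group satisfying the law $w=1$ has $w$-bounded derived length.
\end{proposition}

Quotients of a polydivisible group are polydivisible, and such a group has no proper subgroups of finite index. We need three further properties.

\begin{lemma}\label{div}
Let $G$ be a polydivisible group.
\begin{enumerate}
\item If $Y$ is normal in $G$ and $Y/Y'$ is divisible, then $[G,Y]$ has divisible abelianization.
\item All factors of the derived series of $G$ are divisible.
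\item If $G$ is nilpotent, then $G/Z(G)$ is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=G_0\geq G_1\geq\dots$ be a normal series with divisible abelian factors.

(1) Passing to a quotient, we assume that $[G,Y]$ is abelian of prime exponent, and we show that it is trivial. The image of $[G_i,Y]$ in $G_i/G_{i+1}$ is divisible, hence trivial. If $Y$ centralizes $G_{i+1}$ and $x\in G_i$, then $y\mapsto[x,y]$ is a homomorphism from $Y$ to a group of prime exponent. It is therefore trivial. By induction $Y$ centralizes $G$.

(2) We use induction first on the derived length and then on the length of the series. It is enough to prove that $G'$ is polydivisible when $G$ is nonabelian. Let $A$ be the last nontrivial term of the series. As $[A,G]$ is divisible, we may factor it out and assume that $A$ is central. The statement for $G/A$ shows that $G'A$ is polydivisible. Its derived length is smaller than that of $G$, so the derived factors of $(G'A)'=G''$ are divisible. By (1), so is $G'/G''$.

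(3) The group $Z_2(G)/Z(G)$ embeds in $\operatorname{Hom}(G/G',Z(G))$, which is torsion-free. A nilpotent group with torsion-free centre is torsion-free.
\end{proof}

For the rest of the section $G$ denotes a polydivisible group satisfying $w=1$, and all actions are on the right. Let $F$ be a free group of finite rank $n$. A tuple $g\in G^n$ defines a homomorphism $h\mapsto h(g)$ from $F$ to $G$, which we extend to group rings. The distance between $h,h'\in F$ is the length of $h^{-1}h'$.

A $G$-set $Y$ has {\it type $\ell$} if there are finitely many pairs $(h,h')$ of distinct elements of $F$, each at distance at most $\ell$, with the following property. For every $y\in Y$ and $g\in G^n$, one of the pairs satisfies $yh(g)=yh'(g)$.

A $\Q G$-module $M$ has {\it type $\ell$} if it is spanned by a $G$-invariant set $\Phi$, and there is a finite set $\mathcal R$ of nonzero elements of $\Z F$, each with support of diameter at most $\ell$, with the following property. For every $\phi\in\Phi$ and $g\in G^n$, some $\rho\in\mathcal R$ satisfies $\phi\rho(g)=0$.

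We say that the sets, or the modules, of type $\ell$ are {\it bounded by $f$} if $G^{(f)}$ acts trivially on all of them, for every such group $G$. Modules of type $0$ are zero.

\begin{lemma}\label{sets}
If the modules of type $\ell-1$ are bounded by $f$, then the sets of type $\ell$ are bounded by $f+d_0+1$.
\end{lemma}

\begin{proof}
Let $G$ act faithfully on a set $Y$ of type $\ell$, and put $P=G^{(f)}$. We first show that $P$ centralizes every divisible abelian normal subgroup $A$.

The group $\operatorname{Hom}(A,\Q/\Z)$ is torsion-free, and $G$ acts on it by $(\phi q)(a)=\phi(qaq^{-1})$. Let $\Phi$ consist of the homomorphisms which vanish on the stabilizer $A_y$ of some point $y$. The set $\Phi$ is invariant and separates the elements of $A$. So it is enough to show that its span in $\operatorname{Hom}(A,\Q/\Z)\otimes\Q$ has type $\ell-1$.

Fix $y$ and $g$, and let $\phi$ vanish on $A_y$. For $a=(a_1,\dots,a_n)\in A^n$ write $ag=(a_1g_1,\dots,a_ng_n)$. Given a pair $(h,h')$, the set of $(a_0,a)\in A^{n+1}$ satisfying
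$$ya_0\,h(ag)=ya_0\,h'(ag)$$
is either empty or a coset of a subgroup. These sets cover the divisible group $A^{n+1}$, so by (E) one of them is the whole group. For the corresponding pair put $u=h^{-1}h'$ and $z=yh(g)$. Choosing $a_0$ so that $a_0h(ag)=h(g)$, we see that $u(ag)$ fixes $z$ for all $a$. Hence $u(ag)u(g)^{-1}\in A_z$.

In additive notation this element is $\sum_i\partial_iu(g)\cdot a_i$, where $\partial_i$ is the $i$th Fox derivative and $q\cdot a=qaq^{-1}$. Since $\phi h(g)$ vanishes on $A_z$, the element $(h\,\partial_iu)(g)$ annihilates $\phi$ for every $i$.

The support of $\partial_iu$ consists of initial segments of $u$, and it is nonempty if the $i$th letter occurs in $u$. It contains both $1$ and $u$ only if $u$ begins with that letter and ends with its inverse. In that case some other letter occurs in $u$. Thus for a suitable $i$ the element $h\,\partial_iu$ is nonzero and has support of diameter at most $\ell-1$. This proves the first assertion.

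Next we show, by induction on its derived length, that $P$ is nilpotent. Among the divisible abelian normal subgroups of $G$ which lie in $P$ and contain the last nontrivial derived term of $P$, choose a maximal one, $A$. It is central in $P$. The set of $A$-orbits has type $\ell$, so by induction some $\gamma_c(P)$ preserves every $A$-orbit. As it commutes with $A$, it acts on each orbit by elements of $A$. Hence $\gamma_c(P)A$ is abelian. By Lemma \ref{div}(1) it is divisible, and so $\gamma_c(P)\leq A$.

Finally, by Lemma \ref{div}(3) and Proposition \ref{nilp}, $P/Z(P)$ has derived length at most $d_0$.
\end{proof}

In the next four lemmas we assume that the sets of type $\ell$ are bounded by $f$, and $M$ is a module of type $\ell$ with spanning set $\Phi$. A subgroup acts {\it nilpotently} if some power of its augmentation ideal annihilates $M$.

We shall use the following device twice. Let $N$ be a normal subgroup of $G$, equipped with a right-invariant mean, and fix $\phi\in\Phi$. Call an operator $\sigma$ {\it null} if the set $E=\{z\in N:\phi z\sigma=0\}$ has positive mean. For each $g$, one of the operators $\rho(g)$ with $\rho\in\mathcal R$ is null.

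Suppose that $\sigma$ is null, and let $\Sigma$ be the set of $t\in N$ for which $E\cap Et$ has positive mean. Consideration of a maximal family of translates of $E$ with pairwise intersections of mean zero shows that finitely many translates of $\Sigma$ cover $N$. For $t\in\Sigma$ and $x\in G$, the operator
\begin{equation}\label{op}
t^{-1}\sigma\,t^x-\sigma
\end{equation}
is again null. This operation replaces a group element $y$ occurring in $\sigma$ by $([t,xy^{-1}]-1)y$. In particular it removes the term $x$.

\begin{lemma}\label{abel}
Let $B$ be a normal subgroup inducing a divisible abelian group on $M$. Then $[B,q]$ acts nilpotently for every $q\in G^{(f)}$.
\end{lemma}

\begin{proof}
We may assume that $G$ acts faithfully. Let $S$ be the commutative algebra of operators generated by $B$, and let $J(q)$ be its ideal generated by the elements $[b,q]-1$ with $b\in B$. Then $J(q^{-1})=J(q)$ and $J(qq')\subseteq J(q)+J(q')$.

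Use the above device with $N=B$. We claim that if $\sum_{i=0}^sr_ix_i$ is null, where $r_i\in S$ and $x_i\in G$, then
$$\phi\,r_0\,J(x_1x_0^{-1})\cdots J(x_sx_0^{-1})=0.$$
This is clear for $s=0$. For $s\geq1$ apply (\ref{op}) with $x=x_s$. By induction,
$$\phi\,r_0\,([t,x_sx_0^{-1}]-1)\,J(x_1x_0^{-1})\cdots J(x_{s-1}x_0^{-1})=0$$
for all $t\in\Sigma$. The elements $t\in B$ satisfying this equation form a subgroup. It contains $\Sigma$, so it has finite index and equals $B$. The claim follows.

Consequently, for every $g$ we have
\begin{equation}\label{prod}
\prod_{\rho\in\mathcal R}\ \prod_{h,h'}J\big(h(g)h'(g)^{-1}\big)=0,
\end{equation}
where $(h,h')$ runs over the pairs of distinct elements in the support of $\rho$.

Suppose that $J(q)$ is not nilpotent. By Zorn's lemma there is a family $\mathfrak P$ of ideals of $S$, closed under finite sums, which is maximal subject to no member containing a power of $J(q)$. By maximality, $\mathfrak P$ contains all ideals lying inside its members. Moreover, if it contains a product of two ideals, then it contains one of them. Thus $H=\{x\in G:J(x)\in\mathfrak P\}$ is a subgroup, and $q\notin H$.

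By (\ref{prod}), for every $g$ one of the pairs satisfies $Hh(g)=Hh'(g)$. Applying this to the conjugates of $g$, we see that the set of right cosets of $H$ has type $\ell$. Hence $G^{(f)}\leq H$, and so $q\notin G^{(f)}$.
\end{proof}

\begin{lemma}\label{scal}
Let $B$ be as in Lemma \ref{abel}, and suppose that $B\leq P=G^{(f)}$. Let $X$ be a finitely generated subgroup of $P$ which does not act nilpotently on $M$. Then there is a $P$-module $M^*$ of type $\ell$ with the following properties.
\begin{enumerate}
\item $X$ does not act nilpotently on $M^*$.
\item $M^*$ is a vector space over some field, on which $P$ acts linearly and $B$ acts by scalars.
\item The elements of $P$ which act trivially on $M$ act trivially on $M^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite generating set of $X$. For each $j$ let $\Pi_j$ be the finite set of products of $j$ operators $x-1$ with $x$ in this set. Then $X$ acts nilpotently if and only if some $\Pi_j$ annihilates the spanning set.

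Let $H=\langle q_1,\dots,q_s\rangle$ be a subgroup of $P$ containing $X$. Then $[B,H]$ acts as the product of the groups $[B,q_i]$, hence nilpotently by Lemma \ref{abel}. Let $I$ be its augmentation ideal. The finitely many nonzero layers $MI^i/MI^{i+1}$ are $HB$-modules on which $B$ commutes with $HB$. On one of them $X$ does not act nilpotently.

We check that this layer has type $\ell$, with the same set $\mathcal R$. Fix $\phi$ and $g$. Suppose that for each $\rho$ there is $c_\rho\in[B,H]$ with $\phi c_\rho\,\rho(g)\neq0$. Put $c=\prod c_\rho^{e_\rho}$. For every $\rho'\in\mathcal R$, the vector $\phi c\,\rho'(g)$ is a nonzero polynomial function of the integers $e_\rho$. So for some $c$ none of these vectors vanishes, although $\phi c\in\Phi$. Hence a single $\rho(g)$ annihilates all $\phi c$ with $c\in[B,H]$. The images of the elements of the sets $\phi I^i$ therefore form a suitable spanning set.

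Take an ultraproduct of the chosen layers along the directed set of the subgroups $H$, and pass to the span of the ultraproduct of the spanning sets. Since $\mathcal R$ and each $\Pi_j$ are finite, this is a $P$-module of type $\ell$ satisfying (1) and (3). On it $B$ commutes with $P$. We rename this module $M$.

Let $S$ be the central algebra of operators generated by $B$. The elements $s\in S$ with $M\Pi_js=0$ for some $j$ form a proper ideal $\mathfrak a$. Let $\mathfrak p$ be a prime minimal over $\mathfrak a$. Let $J\subseteq\mathfrak p$ be a finitely generated ideal and let $s\notin\mathfrak p$. We claim that $M\Pi_js\not\subseteq MJ$ for all $j$. Otherwise $M\Pi_{je}s^e\subseteq MJ^e$ for all $e$. By the minimality of $\mathfrak p$ we have $s'J^e\subseteq\mathfrak a$ for some $e$ and some $s'\notin\mathfrak p$. This would give $s^es'\in\mathfrak a$, a contradiction.

Now take an ultraproduct of the modules $M/MJ$ along the set of pairs $(J,s)$, directed by inclusion and divisibility. As before, pass to the span of the limit spanning set. The resulting module is annihilated by $\mathfrak p$. For every $j$, some element of $\Pi_j$ maps some spanning vector to a vector annihilated by no $s\notin\mathfrak p$. Tensoring with the field of fractions of $S/\mathfrak p$, and including scalar multiples in the spanning set, we obtain $M^*$.
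\end{proof}

\begin{lemma}\label{heis}
Suppose that $M$ is a vector space over a field $K$ on which $G$ acts linearly. Let $N$ be a normal subgroup without proper subgroups of finite index, and assume that $N'$ acts by scalars. Then $[N,G^{(f)},N]$ acts trivially.
\end{lemma}

\begin{proof}
We may assume that the action is faithful and that $\Phi$ contains a vector $\phi\neq0$. Put $Z=Z(N)$ and $H=C_G(N/Z)$, so that $N\leq H$. It is enough to show that the $G$-set $G/H$ has type $\ell$.

Fix $g$, and choose $\rho$ such that $\rho(g)=\sum_{i=0}^sc_ix_i$ is null. Here the $c_i$ are nonzero, and the $x_i$ are the values of the distinct elements in the support of $\rho$. Suppose that the cosets $Hx_i$ are pairwise distinct. We shall derive a contradiction.

Consider null $K$-linear combinations of elements of $\bigcup_iNx_i$ in which $x_0$ has a nonzero coefficient and no other term lies in $Zx_0$. The operator $\rho(g)$ is one of them. Let $x$ be a term in $Nx_i$ with $i\geq1$, and apply (\ref{op}). This removes $x$ and multiplies the other terms in $Nx_i$ by scalars. It creates no terms in a coset of $N$ which had none.

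The new terms in $Nx_0$ are the old ones multiplied, modulo $Z$, by $[t,x_ix_0^{-1}]$. The map $t\mapsto[t,x_ix_0^{-1}]Z$ is a nontrivial homomorphism, so its kernel has infinite index in $N$. By (E) we can choose $t\in\Sigma$ so that no new term lies in $Zx_0$. In this way we clear the cosets $Nx_1,\dots,Nx_s$ one after another.

Now let $x\neq x_0$ be a remaining term. Since $xx_0^{-1}\in N\setminus Z$, by (E) some $t\in\Sigma$ does not commute with it. The operation (\ref{op}) removes $x$ and multiplies every other term by a scalar. For $x_0$ this scalar is nonzero. Eventually a nonzero multiple of $x_0$ is null, which contradicts $\phi\neq0$.
\end{proof}

\begin{lemma}\label{mods}
The modules of type $\ell$ are bounded by $(3f+1)(d_0+1)+1$.
\end{lemma}

\begin{proof}
Let $D$ be least such that $G^{(D)}$ acts trivially on $M$, and suppose that $D$ exceeds the stated number. The group induced by $G^{(D-d_0-1)}$ has derived length $d_0+1$. A group acting faithfully and nilpotently on a $\Q$-space is torsion-free nilpotent. So by Proposition \ref{nilp}, some finitely generated subgroup $X$ of $G^{(D-d_0-1)}$ does not act nilpotently.

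For $j=0,1,\dots,d_0+1$ we construct a $G^{(3fj)}$-module of type $\ell$ on which $G^{(D-j)}$ acts trivially and $X$ does not act nilpotently. For $j=d_0+1$ this is absurd. For $j=0$ we take $M$.

Suppose that the module has been constructed for some $j\leq d_0$. Put
$$G_i=G^{(3fj+if)}\quad(i=0,1,2,3),\qquad N=G^{(D-j-2)},\qquad B=N'.$$
Our assumption on $D$ ensures that $N$ and $X$ lie in $G_3'$. By Lemma \ref{div}(2), $B$ induces a divisible abelian group. Lemma \ref{scal} gives a $G_1$-module on which $B$ acts by scalars.

By Lemma \ref{heis}, $[N,G_2]$ commutes with $N$ on this module. Hence $B_1=[N,G_2]B$ induces an abelian group. This group is divisible, because $B_1/B$ and the image of $B$ are divisible. Apply Lemma \ref{scal} to $G_2$ and $B_1$. On the resulting $G_3$-module the subgroup $[N,G_3,G_3]$ acts trivially. By the three subgroups lemma, so does $[N,G_3']$, which contains $B$. This is the module required for $j+1$.
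\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
Start from the modules of type $0$, and apply Lemmas \ref{sets} and \ref{mods} alternately. We find that the sets of type $\ell$ are bounded by a number depending only on $w$ and $\ell$. The pair $(1,w)$ shows that the regular action of $G$ has type equal to the length of $w$.
\end{proof}

\section{The main theorem}

All the ingredients are now in place. We repeat the statement before proving it.
\medskip

\noindent{\sc Theorem.} {\em Let $w$ be a nontrivial group word. There are $w$-bounded numbers $d$ and $p_0$ such that every finite group which satisfies the law $w=1$, and whose order has no prime divisor smaller than $p_0$, is soluble with derived length at most $d$.}

\begin{proof}
Let $d$ be the bound from Proposition \ref{poly}, and suppose that no suitable $p_0$ exists. Then for each $i\geq3$ there is a finite group $G_i$ satisfying $w=1$, with $G_i^{(d)}\neq1$, whose order has no prime divisor smaller than $i$. These groups have odd order and so are soluble \cite{ft}. Passing to quotients, we may assume that each has derived length exactly $d+1$.

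Let $G$ be a nonprincipal ultraproduct of the $G_i$. It satisfies $w=1$ and has derived length $d+1$. The ultraproducts of the terms $G_i^{(j)}$ form a normal series of $G$ with abelian factors. These factors are divisible, since any given prime divides only finitely many of the orders $|G_i|$. Thus $G$ is polydivisible, contrary to Proposition \ref{poly}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Case (1) follows from the theorem and case (2) from Proposition \ref{nilp}. In case (3) we argue as in \cite[Lemma 4.3]{shu}. We may assume that $G$ is finitely generated, and we fix an order on it. All convex subgroups are normal, and all terms of the derived series are finitely generated \cite[Lemma 4.2 and Corollary 2.10]{shu}.

Let $C$ be a convex subgroup with $G/C$ soluble. Then $G/C$ is polycyclic and ordered, so its derived group is torsion-free nilpotent \cite[Theorem 3.3.1]{bmr}. By Proposition \ref{nilp} we have $G^{(d_0+1)}\leq C$.

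Suppose that $G^{(d_0+1)}\neq1$, and let $R$ be the smallest convex subgroup containing it. As $G^{(d_0+1)}$ is finitely generated, $R$ has a largest proper convex subgroup $C$. By H\"older's theorem $R/C$ is abelian. Then $G/C$ is soluble, and so $G^{(d_0+1)}\leq C$, a contradiction. Hence $G^{(d_0+1)}=1$ and $G$ is polycyclic.
\end{proof}

We finish by showing that case (3) fails without its Engel-like hypothesis. The method of ordering a group through relation modules goes back to Smirnov \cite{smi}.

\begin{proposition}
For every prime $p\geq5$ there is an orderable group which satisfies the law $[[x^p,y^p],[z^p,t^p]]=1$ and is not virtually soluble.
\end{proposition}

\begin{proof}
Let $F/R$ be a finite group of exponent $p$, with $F$ free. Let $F=F_0\geq\dots\geq F_s=R$ be the preimage of its derived series. Put $R_0=F$ and $R_{i+1}=F_i'$. Each factor $R_i/R_{i+1}$ embeds in the free abelian group $F_i/F_i'$. Hence every $F/R_i$ is left-orderable, and $R_i'\leq R_{i+1}$.

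The factor $R_i'/R_{i+1}'$ lies in the relation module $R_{i+1}/R_{i+1}'$. By the Magnus embedding, this module lies in a free module over $\Z[F/R_{i+1}]$. It therefore has an $F$-invariant order, given by the sign of the leading coefficient. The top factor $F/R_0'$ is free abelian. Combining these orders lexicographically, we order the group $F/R_{s+1}'=F/R''$.

This group is soluble and satisfies the stated law. By \cite{raz} its derived length can be made arbitrarily large. The direct product of a sequence of such groups with unbounded derived length is orderable and locally soluble, but not soluble. Hence it is not virtually soluble.
\end{proof}

\end{document}
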